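\documentclass[11pt]{article}
\usepackage{amsmath,amsfonts,amssymb,amsthm}
\newcommand{\C}{\mathbb{C}}
\newcommand{\N}{\mathbb{N}}
\newcommand{\A}{\mathcal{A}}
\newcommand{\B}{\mathcal{B}}
\newcommand{\R}{\mathcal{R}}
\newcommand{\h}{\mathfrak{h}}
\newcommand{\dv}{\operatorname{div}}
\newcommand{\GRic}{\operatorname{GRic}}
\newcommand{\Ric}{\operatorname{Ric}}
\newcommand{\Spin}{\operatorname{Spin}}
\newcommand{\rk}{\operatorname{rk}}
\newcommand{\lb}[2]{[{#1}\,{}_{\lambda}\,{#2}]}
\newcommand{\al}{\alpha}
\newcommand{\bt}{\beta}
\newcommand{\ga}{\gamma}
\newcommand{\bb}{{\bar\beta}}
\newcommand{\bg}{{\bar\gamma}}
\newcommand{\bd}{{\bar\delta}}
\newtheorem{thm}{Theorem}[section]
\newtheorem{prop}[thm]{Proposition}
\newtheorem{coro}[thm]{Corollary}
\newtheorem{lem}[thm]{Lemma}
\theoremstyle{definition}
\newtheorem{de}[thm]{Definition}
\newtheorem{exa}[thm]{Example}
\newtheorem{rem}[thm]{Remark}
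\numberwithin{equation}{section}

\begin{document}

\begin{center}
{\Large\bf Superconformal algebras associated with Courant algebroids and the Ricci tensor}
\end{center}
\begin{center}
Claude\\
Autonomous unpublished manuscript
\end{center}

\begin{abstract}
A Courant algebroid gives rise to a sheaf of supersymmetric vertex algebras, which for $TM\oplus T^*M$ is the chiral de Rham complex. We show that a generalized metric splits the supercurrent of this sheaf into two canonical components, and that their bracket is exactly the generalized Ricci tensor. The components generate commuting Neveu--Schwarz algebras if and only if the metric is generalized Ricci flat, and the central charges are then given by the generalized scalar curvature. In particular, the chiral de Rham complex of every Ricci flat manifold contains two commuting $N=1$ superconformal algebras. For holonomy $\Spin(7)$, we prove that they extend to two commuting copies of the Shatashvili--Vafa algebra.
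\end{abstract}

\section{Introduction}

A Courant algebroid records the brackets among the fields of weights zero and one in a classical chiral field theory. Yamskulna \cite{y} made this precise: the two lowest pieces of an $\N$-graded vertex Poisson algebra form a Courant algebroid, and every Courant algebroid occurs in this way. Deformations of these structures to vertex algebras meet an obstruction, a Pontryagin class \cite{gms,br}, which disappears once each current is given a fermionic partner. The outcome is a sheaf $V$ of supersymmetric vertex algebras attached to the Courant algebroid \cite{he1}. For $TM\oplus T^*M$ it is the smooth chiral de Rham complex of $M$ \cite{msv,ll}.

The sheaf $V$ is regarded as a Hamiltonian quantization of the supersymmetric sigma model \cite{ehkz1}. That model has a left-moving and a right-moving supercurrent, and its conformal invariance at one loop is expressed by the supergravity equations \cite{cfmp}. One therefore wants to know when $V$ contains two commuting superconformal algebras that reflect a given metric. Ben-Zvi, Heluani and Szczesny \cite{bhs} found a single $N=1$ algebra for every Riemannian metric. Commuting pairs have been constructed for Calabi--Yau and hyperk\"ahler manifolds \cite{he1,ehkz2}, for generalized Calabi--Yau metric manifolds \cite{hz}, and for holonomy $G_2$ \cite{rd}. There are also $N=2$ algebras for solutions of the Hull--Strominger system \cite{aag}, and $G_2$ algebras for certain group manifolds \cite{dgg}. Each of these constructions starts from parallel forms or spinors. As far as we know, it has remained open whether Ricci flatness alone suffices, and whether the expected result holds for holonomy $\Spin(7)$. See \cite{ehkz2} and the survey \cite{he2} for this circle of questions.

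We answer both questions, in the setting of Courant algebroids. Let $E$ be a Courant algebroid with a divergence. The divergence determines a supercurrent $G$ in $V$. A generalized metric $E=E_+\oplus E_-$ determines an involution of $V$, and hence a decomposition $G=G_++G_-$ into eigenvectors. Our main result, Theorem \ref{anomaly}, is the identity
\begin{equation}\label{main}
\lb{G_+}{G_-}=(2\lambda+\partial)\sum_{\al,\bb}\GRic(e_\al,e_\bb)\,\psi(e_\al)\psi(e_\bb).
\end{equation}
Here $e_\al$ and $e_\bb$ are orthonormal frames of $E_+$ and $E_-$, the fields $\psi(e)$ are the fermions of $V$, and $\GRic$ is the generalized Ricci tensor of \v Severa and Valach \cite{sv}. The identity is exact, with no terms of higher order in the curvature. It implies that $G_+$ and $G_-$ generate commuting Neveu--Schwarz algebras precisely when $\GRic=0$. The central charges are then $\frac32\rk E_\pm+3\R_\pm$, where $\R_\pm$ is the generalized scalar curvature (Theorem \ref{equiv}). For exact Courant algebroids, this identifies the supergravity equations for a metric, a three-form and a dilaton with the commutation and the central charges of two fields (Corollary \ref{exact}).

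Now suppose that $E_+$ has a torsion-free $\Spin(7)$- or $G_2$-structure. We show that $G_+$ is then a highest weight vector for the Ising or tricritical Ising algebra formed from the fermions. This forces both Ricci flatness and the relations of the Shatashvili--Vafa algebra (Theorem \ref{holonomy}). The $\Spin(7)$ case of the chiral de Rham complex follows. The argument also extends the theorem of \cite{rd} to Courant algebroids with flux and dilaton.

Several ingredients come from earlier work. Factoring out free fermions goes back to \cite{kt,gs}, and over a point $G$ is the Kac--Todorov vector. The role of the Ising algebras was discovered by Shatashvili and Vafa \cite{shv}. In the physics literature, Adamo, Casali and Skinner \cite{acs} obtained the supergravity equations as the exact anomalies of a different current algebra, that of the ambitwistor string. Hohm, Siegel and Zwiebach \cite{hsz} studied a bosonic analogue, in which higher derivative terms do occur. What makes (\ref{main}) accessible is the involution. It defines $G_\pm$ globally, and it reduces their bracket to a single coefficient.

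Section 2 collects the definitions and describes $V$ locally. Section 3 constructs $G$, Section 4 proves (\ref{main}) and its consequences, and Section 5 treats special holonomy. The rules for $\lambda$-brackets and the contractions we need are in the appendix. Vertex algebra conventions follow \cite{k}, with $\partial$ the translation operator. Repeated indices are summed unless we say otherwise.

\section{Courant algebroids, and supersymmetric vertex algebras}

Let $M$ be a manifold, possibly a point, and let $\A$ be its sheaf of complex-valued smooth functions. Real bundles are complexified. All identities are local and may be read on stalks.

\begin{de}
A {\em Courant algebroid} is a locally free $\A$-module $E$ of finite positive rank with a nondegenerate symmetric pairing $\langle\ ,\ \rangle$, a Leibniz bracket $[\ ,\ ]$, and a bracket-preserving $\A$-linear map $\pi$ from $E$ to vector fields, subject to the following conditions. If $D:\A\to E$ is defined by $\langle u,Df\rangle=\pi(u)f$, then $\pi\circ D=0$ and
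\begin{gather*}
[u,fv]=f[u,v]+(\pi(u)f)v,\qquad [u,v]+[v,u]=D\langle u,v\rangle,\\
\pi(u)\langle v,w\rangle=\langle[u,v],w\rangle+\langle v,[u,w]\rangle .
\end{gather*}
\end{de}

\begin{de}
By a {\em divergence} we mean a $\C$-linear map $\dv:E\to\A$ such that
\begin{equation}\label{div}
\dv(fu)=f\dv u+\pi(u)f,\qquad \dv[u,v]=\pi(u)\dv v-\pi(v)\dv u .
\end{equation}
\end{de}

A nowhere vanishing density $\mu$ defines a divergence by $\dv u=\mu^{-1}L_{\pi(u)}\mu$. Symmetrizing the second identity in (\ref{div}) gives $\dv D\langle u,v\rangle=0$. Every function is locally a pairing, so $\dv\circ D=0$. We fix $E$ and a divergence for the rest of the paper.

Let $(e_i)$ be a local orthonormal frame, and put
$$\pi_i=\pi(e_i),\qquad d_i=\dv e_i,\qquad t_{ijk}=\langle[e_i,e_j],e_k\rangle .$$
The functions $t_{ijk}$ are totally antisymmetric, $Df=(\pi_if)e_i$, and (\ref{div}) gives
\begin{equation}\label{flat}
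(\pi_k+d_k)t_{ijk}=\pi_id_j-\pi_jd_i .
\end{equation}

\begin{de}
A {\em generalized metric} is an orthogonal decomposition $E=E_+\oplus E_-$. Its {\em generalized Ricci tensor} \cite{sv} is given, for $u\in E_+$ and $w\in E_-$, by
$$\GRic(u,w)=\dv([w,u]_+)-\pi(w)\dv u-\operatorname{Tr}_{E_+}\big(z\mapsto[[z,w]_-,u]_+\big),$$
where the subscripts denote the projections to $E_\pm$.
\end{de}

An orthonormal frame is {\em adapted} if it consists of a frame $(e_\al)$ of $E_+$ and a frame $(e_{\bar\al})$ of $E_-$. Plain Greek indices refer to $E_+$, barred ones to $E_-$, and Latin indices to all of $E$. In an adapted frame,
\begin{equation}\label{gric}
\GRic(e_\al,e_\bb)=t_{\al\ga\bd}\,t_{\bb\ga\bd}-(\pi_\ga+d_\ga)t_{\al\bb\ga}-\pi_\bb d_\al .
\end{equation}
The {\em generalized scalar curvature} is, in our normalization,
\begin{equation}\label{scal}
\R_+=\tfrac16t_{\al\bt\ga}t_{\al\bt\ga}+\tfrac12t_{\al\bt\bg}t_{\al\bt\bg}-2\pi_\al d_\al-d_\al d_\al .
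\end{equation}
The function $\R_-$ is obtained by exchanging plain and barred indices. Both are independent of the adapted frame, as Theorem \ref{anomaly} will also show.

\begin{exa}\label{sugra}
Let $E=TM\oplus T^*M$ with the pairing $\langle X+\xi,Y+\eta\rangle=\xi(Y)+\eta(X)$ and the Dorfman bracket twisted by a closed three-form $H$. Let $g$ be a pseudo-Riemannian metric and $\phi$ a function. Take $E_\pm$ to be the graph of $\pm g$, and take the divergence of $e^{-2\phi}\mathrm{vol}_g$. Then $\GRic=0$ is equivalent to
\begin{equation}\label{beta}
\Ric_{ab}-\tfrac14H_{acd}H_b{}^{cd}+2\nabla_a\nabla_b\phi=0,\qquad \nabla^c(e^{-2\phi}H_{cab})=0 .
\end{equation}
Moreover $\R_\pm=\pm\frac12 s$, where
$$s=R_g+4\nabla^a\nabla_a\phi-4|d\phi|^2-\tfrac1{12}H_{abc}H^{abc}.$$
See \cite{csw,sv}. For suitable transitive Courant algebroids one obtains the equations of heterotic supergravity instead \cite{gf}.
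\end{exa}

\begin{de}\label{susy}
A {\em supersymmetric vertex algebra over $E$} is a sheaf of graded vertex superalgebras $V=\coprod_{n\in\frac12\N}V_n$, with $V_0=\A$ and with $V_n$ of parity $2n$, equipped with
\begin{enumerate}
\item an odd derivation $S$ of weight $\frac12$ such that $S^2=\partial$, and
\item a $\C$-linear map $\psi:E\to V_{1/2}$.
\end{enumerate}
Writing $J(u)=S\psi(u)$, we require that $V$ be locally generated by $\A$, $\psi(E)$ and $J(E)$, and that
\begin{gather*}
f_{(-1)}g=fg,\qquad f_{(-1)}\psi(u)=\psi(fu),\qquad Sf=\psi(Df),\\
\lb{\psi(u)}{\psi(v)}=\langle u,v\rangle,\qquad \lb{J(u)}{\psi(v)}=\psi([u,v]).
\end{gather*}
\end{de}

For reasons of weight, functions commute with functions and with $\psi(E)$. Applying $S$ to the relations, we get
\begin{equation}\label{JJ}
\lb{J(u)}{f}=\pi(u)f,\qquad \lb{J(u)}{J(v)}=J([u,v])+\lambda\langle u,v\rangle,\qquad J(Df)=\partial f .
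\end{equation}
The first two brackets are those of the vertex Poisson algebra attached to $E$ in \cite{y}.

Heluani \cite[Proposition 4.1]{he1} constructs the universal sheaf with these generators and relations for any Courant algebroid, with a rescaled pairing. For Example \ref{sugra} it is the chiral de Rham complex twisted by $H$, which is locally a $\beta\gamma$-$bc$ system and has $V_0=\A$. For a quadratic Lie algebra it is the supersymmetric affine vertex algebra. Tensor products of these two cases give local models for transitive Courant algebroids. From now on, $V$ is any sheaf as in Definition \ref{susy}.

Given an orthonormal frame, put $\psi_i=\psi(e_i)$, $J_i=J(e_i)$ and
\begin{equation}\label{bi}
b_i=J_i+\tfrac12t_{ijk}\psi_j\psi_k .
\end{equation}
Let $F$ be the free fermion algebra generated by the $\psi_i$, and let $\B$ be its commutant in $V$.

\begin{lem}\label{local}
Locally $V=\B\otimes F$. The algebra $\B$ is purely even and is generated by $\A$ and the $b_i$. In particular, $\psi:E\to V_{1/2}$ is bijective, and an odd element that commutes with every $\psi_i$ is zero. Moreover,
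\begin{equation}\label{bb}
\lb{b_i}{f}=\pi_if,\qquad b_{i(1)}b_j=\delta_{ij}+\tfrac12t_{ikl}t_{jkl}.
\end{equation}
\end{lem}

\begin{proof}
Write $q_i=\frac12t_{ijk}\psi_j\psi_k$. Then $\lb{\psi_j}{q_i}=t_{ijk}\psi_k=-\lb{\psi_j}{J_i}$, so $b_i\in\B$. A vertex superalgebra containing $F$ is the tensor product of $F$ and its commutant \cite{gs,k}. Since $J(fe_i)=S(f_{(-1)}\psi_i)$, the algebra $V$ is generated by $F$ and by the even elements $f$ and $b_i$ of $\B$. These elements therefore generate $\B$.

The first formula in (\ref{bb}) follows from (\ref{JJ}). It implies $b_{i(1)}q_j=q_{i(1)}b_j=0$. By Lemma \ref{wick}, $q_{i(1)}q_j=-\frac12t_{ikl}t_{jkl}$. Expanding $\delta_{ij}=(b_i-q_i)_{(1)}(b_j-q_j)$ gives the second formula.
\end{proof}

Products such as $b_i\psi_j$ and $f\psi_i\psi_j$ are always taken in the decomposition $\B\otimes F$.

\section{From divergences to Neveu--Schwarz algebras}

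We first show that $S$ is the zero mode of a global field. For the chiral de Rham complex this is known from \cite{bhs}. We need the characterization and the local formula below.

\begin{prop}\label{G}
There is a unique global section $G$ of $V_{3/2}$ such that
\begin{equation}\label{Gpsi}
\lb{G}{\psi(u)}=J(u)+\lambda\dv u\qquad(u\in E).
\end{equation}
It satisfies $G_{(0)}=S$, and in any orthonormal frame
\begin{equation}\label{Gloc}
G=b_i\psi_i-\tfrac16t_{ijk}\psi_i\psi_j\psi_k-\partial(d_i\psi_i).
\end{equation}
\end{prop}

\begin{proof}
Lemma \ref{local} shows that (\ref{Gpsi}) has at most one local solution. It thus suffices to prove that (\ref{Gloc}) has the stated properties, since the local solutions will then glue.

From (\ref{Gloc}) we find $\lb{\psi_i}{G}=J_i-(\lambda+\partial)d_i$ and $\lb{f}{G}=-(\pi_if)\psi_i$. By skew symmetry,
$$\lb{G}{\psi_i}=J_i+\lambda d_i,\qquad \lb{G}{f}=\psi(Df).$$
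So the odd derivation $\delta=G_{(0)}-S$ kills $\A$ and the $\psi_i$, and hence all of $\psi(E)$. Applying $\delta$ to $\lb{J_i}{\psi_j}=\psi([e_i,e_j])$, we see that the odd element $\delta J_i$ commutes with every $\psi_j$. Therefore $\delta J_i=0$, and $\delta=0$. Finally,
$$G_{(1)}f_{(-1)}\psi_i=fd_i+\psi(Df)_{(0)}\psi_i=fd_i+\pi_if=\dv(fe_i).\qedhere$$
\end{proof}

Put $T=\frac12SG$. Let $T_F=\frac12(\partial\psi_i)\psi_i$ be the conformal vector of $F$.

\begin{lem}\label{T}
We have $T_{(0)}=\partial$, and $T_{(1)}$ acts on $V_n$ as $n$. In any orthonormal frame, $T-T_F\in\B$.
\end{lem}

\begin{proof}
Since $S$ is an odd derivation, $2T_{(n)}=SG_{(n)}+G_{(n)}S$. Thus $T_{(0)}=S^2=\partial$.

Write $G_{(1)}J(u)=\psi(w)$ with $w\in E$. By (\ref{Gpsi}), the anticommutator of $G_{(1)}$ and $\psi(v)_{(0)}$ is $J(v)_{(1)}+(\dv v)_{(0)}$. Also $\psi(v)_{(0)}J(u)=-\psi([u,v])$. Using (\ref{div}), we obtain
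\begin{align*}
\langle v,w\rangle&=\psi(v)_{(0)}G_{(1)}J(u)=\langle u,v\rangle-\pi(u)\dv v+\dv[u,v]\\
&=\langle u,v\rangle-\pi(v)\dv u .
\end{align*}
Hence $w=u-D\dv u$. It follows that
\begin{align*}
2T_{(1)}f&=\dv Df=0,\\
2T_{(1)}\psi(u)&=\psi(D\dv u)+\psi(w)=\psi(u),\\
2T_{(1)}J(u)&=J(w)+G_{(1)}\partial\psi(u)=J(w)+\partial\dv u+J(u)=2J(u).
\end{align*}
So $T_{(1)}$ gives the weights of the generators. Together with $T_{(0)}=\partial$ and the commutator formula, this shows that $T_{(1)}$ is the weight operator. In particular $\lb{T}{\psi_i}=(\partial+\frac12\lambda)\psi_i=\lb{T_F}{\psi_i}$.
\end{proof}

We say that an odd element $G'$ and an even element $T'$ satisfy the {\em Neveu--Schwarz relations} with central charge $c'$ if $c'$ is central and
\begin{gather*}
\lb{G'}{G'}=2T'+\tfrac13c'\lambda^2,\qquad \lb{T'}{G'}=(\partial+\tfrac32\lambda)G',\\
\lb{T'}{T'}=(\partial+2\lambda)T'+\tfrac1{12}c'\lambda^3 .
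\end{gather*}
A function $c'$ is central exactly when $Dc'=0$. If $\pi$ is surjective, this means that $c'$ is locally constant.

\begin{prop}\label{NS}
Suppose that $G=G'+G''$ with $G',G''\in V_{3/2}$ and $\lb{G'}{G''}=0$. Then $G'$ and $T'=\frac12SG'$ satisfy the Neveu--Schwarz relations with central charge $c'=\frac32G'_{(2)}G'$. In particular, so do $G$ and $T$.
\end{prop}

\begin{proof}
Since $S=G_{(0)}$, we have $2T'=G'_{(0)}G'$ and $2(T-T')=G''_{(0)}G''$. The latter element commutes with $G'$. By Lemma \ref{T} and skew symmetry, with $Z=T_{(2)}G'\in V_{1/2}$,
\begin{align*}
\lb{G'}{G'}&=2T'+\tfrac13(\lambda\partial+\lambda^2)c',\\
\lb{T'}{G'}&=(\partial+\tfrac32\lambda)G'+\tfrac12\lambda^2Z,\\
\lb{G'}{T'}&=(\tfrac12\partial+\tfrac32\lambda)G'-\tfrac12(\lambda+\partial)^2Z .
\end{align*}
The identity $S\lb{G'}{G'}=2\lb{T'}{G'}-2\lb{G'}{T'}$ now reads
$$\tfrac13(\lambda\partial+\lambda^2)Sc'=\lambda^2Z+(\lambda+\partial)^2Z .$$
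Its constant term is $\partial^2Z=0$. If $Z=z_i\psi_i$, then $\psi_{i(2)}\partial^2Z=2z_i$, so $Z=0$. Hence $Sc'=0$, which gives $Dc'=0$ and $\partial c'=0$. This proves the first two relations. The third follows by applying $S$ to the second and using $ST'=\frac12\partial G'$. For the last assertion, take $G''=0$.
\end{proof}

\section{Neveu--Schwarz algebras associated with generalized metrics}

Let $E=E_+\oplus E_-$ be a generalized metric. In an adapted frame, let $\sigma$ be the automorphism of $V=\B\otimes F$ that fixes $\B$ and the $\psi_{\bar\al}$ and sends $\psi_\al$ to $-\psi_\al$.

\begin{lem}\label{sigma}
The involution $\sigma$ is independent of the adapted frame, and $\sigma T=T$.
\end{lem}

\begin{proof}
Let $e'_i=g_{ij}e_j$ be a second adapted frame, so that $g$ is block diagonal. Then $\sigma$ fixes $\A$ and acts on the $\psi'_i$ by the required signs. It remains to show that it fixes each $b'_i$.

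Fix $i$ and write $b'_i=y+\frac12m_{kl}\psi_k\psi_l$, with $y\in\B$ and $m$ an antisymmetric matrix of functions. By (\ref{bb}), $y_{(0)}$ acts on functions as $\pi(e'_i)$. Therefore
$$0=b'_{i(0)}\psi'_j=\big(\pi(e'_i)g_{jl}-g_{jk}m_{kl}\big)\psi_l .$$
Thus $m=g^{-1}\pi(e'_i)g$ is block diagonal, and $\sigma b'_i=b'_i$.

Finally, $\sigma$ fixes $T_F$, and $T-T_F\in\B$ by Lemma \ref{T}.
\end{proof}

We can therefore define global sections
$$G_+=\tfrac12(G-\sigma G),\qquad G_-=\tfrac12(G+\sigma G),\qquad T_\pm=\tfrac12SG_\pm .$$
Exchanging $E_+$ and $E_-$ composes $\sigma$ with the parity involution, so it exchanges $G_+$ and $G_-$.

\begin{thm}\label{anomaly}
For every generalized metric,
\begin{align}
\lb{G_+}{G_-}&=(2\lambda+\partial)\,r,\qquad r=\GRic(e_\al,e_\bb)\,\psi_\al\psi_\bb,\label{an1}\\
\tfrac32\,G_{\pm(2)}G_\pm&=\tfrac32\rk E_\pm+3\R_\pm .\label{an2}
\end{align}
\end{thm}

\begin{proof}
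We first reduce (\ref{an1}) to one coefficient. The bracket $\lb{G_+}{G_-}$ changes sign under $\sigma$, whereas $V_0$ is fixed. So it has the form $\rho_0+\lambda\rho_1$. By skew symmetry, the part of $\lb{G}{G}$ that changes sign under $\sigma$ is
$$\lb{G_+}{G_-}+\lb{G_-}{G_+}=2\rho_0-\partial\rho_1 .$$
But $\lb{G}{G}$ is fixed by $\sigma$, by Proposition \ref{NS} and Lemma \ref{sigma}. Hence $\rho_0=\frac12\partial\rho_1$, and it remains to prove that $\rho_1=G_{+(1)}G_-$ equals $2r$.

Let $P_{ijk}=-t_{ijk}$ if an odd number of $i,j,k$ refer to $E_+$, and $P_{ijk}=0$ otherwise. Let $Q=-t-P$. With $\hat P=\frac16P_{ijk}\psi_i\psi_j\psi_k$, formula (\ref{Gloc}) gives $G_\pm=G^0_\pm-\partial w_\pm$, where
$$G^0_+=b_\al\psi_\al+\hat P,\qquad G^0_-=b_\bb\psi_\bb+\hat Q,\qquad w_+=d_\al\psi_\al,\qquad w_-=d_\bb\psi_\bb .$$
Here $w_+$ commutes with $w_-$, and the brackets of $w_\mp$ with $G^0_\pm$ are independent of $\lambda$. By sesquilinearity and skew symmetry,
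$$\rho_1=G^0_{+(1)}G^0_-\;-\;w_{-(0)}G^0_+\;+\;w_{+(0)}G^0_- .$$
By Lemma \ref{wick} and (\ref{bb}), each term is a combination of the $\psi_\al\psi_\bb$, with the following coefficients.
$$
\renewcommand{\arraystretch}{1.4}
\begin{array}{l|l}
\text{term}&\text{coefficient of }\psi_\al\psi_\bb\\ \hline
(b_\ga\psi_\ga)_{(1)}(b_\bg\psi_\bg)&\frac12t_{\al\ga\delta}t_{\bb\ga\delta}+t_{\al\ga\bd}t_{\bb\ga\bd}+\frac12t_{\al\bg\bd}t_{\bb\bg\bd}\\
\hat P_{(1)}\hat Q&-\frac12t_{\al\ga\delta}t_{\bb\ga\delta}+t_{\al\ga\bd}t_{\bb\ga\bd}-\frac12t_{\al\bg\bd}t_{\bb\bg\bd}\\
(b_\ga\psi_\ga)_{(1)}\hat Q&-\pi_\ga t_{\al\bb\ga}\\
\hat P_{(1)}(b_\bg\psi_\bg)&\pi_\bg t_{\al\bb\bg}\\
-w_{-(0)}G^0_+&-\pi_\al d_\bb+d_\bg t_{\al\bb\bg}\\
w_{+(0)}G^0_-&-\pi_\bb d_\al-d_\ga t_{\al\bb\ga}
\end{array}
$$
In the second row, the outer terms come from $-\frac12P_{\al kl}Q_{\bb kl}\psi_\al\psi_\bb$, and the middle term comes from $-\frac12P_{\bb kl}Q_{\al kl}\psi_\bb\psi_\al$. There is no triple contraction, because $P_{ijk}Q_{ijk}=0$ term by term. The sum of the six rows is
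$$2t_{\al\ga\bd}t_{\bb\ga\bd}-(\pi_\ga+d_\ga)t_{\al\bb\ga}+(\pi_\bg+d_\bg)t_{\al\bb\bg}-\pi_\al d_\bb-\pi_\bb d_\al .$$
By (\ref{flat}),
$$(\pi_\bg+d_\bg)t_{\al\bb\bg}=\pi_\al d_\bb-\pi_\bb d_\al-(\pi_\ga+d_\ga)t_{\al\bb\ga}.$$
After this substitution the sum is twice the expression (\ref{gric}). This proves (\ref{an1}).

For (\ref{an2}), sesquilinearity and skew symmetry give
$$G_{+(2)}G_+=G^0_{+(2)}G^0_+-4\,G^0_{+(1)}w_+-2\,w_{+(0)}w_+ .$$
We have $G^0_{+(1)}w_+=\pi_\al d_\al$ and $w_{+(0)}w_+=d_\al d_\al$. By Lemma \ref{wick} and (\ref{bb}),
\begin{align*}
G^0_{+(2)}G^0_+&=b_{\al(1)}b_\al-\tfrac16P_{ijk}P_{ijk}\\
&=\rk E_++\tfrac12t_{\al kl}t_{\al kl}-\tfrac16t_{\al\bt\ga}t_{\al\bt\ga}-\tfrac12t_{\al\bb\bg}t_{\al\bb\bg}\\
&=\rk E_++\tfrac13t_{\al\bt\ga}t_{\al\bt\ga}+t_{\al\bt\bg}t_{\al\bt\bg}.
\end{align*}
Thus $G_{+(2)}G_+=\rk E_++2\R_+$ by (\ref{scal}). The case of $G_-$ is symmetric.
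\end{proof}

\begin{thm}\label{equiv}
The sections $G_+$ and $G_-$ commute if and only if $\GRic=0$. In that case $(G_+,T_+)$ and $(G_-,T_-)$ generate two commuting Neveu--Schwarz algebras, with $T_++T_-=T$ and central charges
$$c_\pm=\tfrac32\rk E_\pm+3\R_\pm .$$
\end{thm}

\begin{proof}
Since $\psi_{\bb(0)}\psi_{\al(0)}r=\GRic(e_\al,e_\bb)$, the first assertion follows from (\ref{an1}). If $G_+$ and $G_-$ commute, then so do the subalgebras they generate, and these contain $T_\pm=\frac12G_{\pm(0)}G_\pm$. Now apply Proposition \ref{NS} and (\ref{an2}).
\end{proof}

\begin{coro}\label{exact}
In the situation of Example \ref{sugra}, the sections $G_+$ and $G_-$ of the twisted chiral de Rham complex commute if and only if $(g,H,\phi)$ satisfies (\ref{beta}). They then generate commuting Neveu--Schwarz algebras of central charges $\frac32(\dim M\pm s)$.

In particular, for $H=0$ and $\phi=0$ they commute if and only if $g$ is Ricci flat, and then both central charges equal $\frac32\dim M$.\qed
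\end{coro}

\begin{rem}
The equations (\ref{beta}) together with $s=0$ are the equations of motion of the common sector of supergravity. They hold precisely when $G_+$ and $G_-$ commute and have the central charges of flat space. The ``only if'' statements concern the canonical components $G_\pm$. We do not claim that every decomposition of $G$ into commuting parts comes from a generalized metric.
\end{rem}

\section{Shatashvili--Vafa algebras associated with special holonomy}

Let $K$ be the complex group $\Spin(7)\subset SO(8)$ or $G_2\subset SO(7)$, and let $\h$ be its Lie algebra. Assume that $E_+$ has rank $8$ or $7$ respectively, and that it has a $K$-structure. That is, $M$ is covered by orthonormal frames of $E_+$ that are related by $K$-valued functions. We use only these frames.

We recall some facts about free fermions from \cite{shv}. Let $F_+$ be the algebra generated by the $\psi_\al$. It contains the currents $q(\xi)=\frac12\xi_{\al\bt}\psi_\al\psi_\bt$ for $\xi\in\h$. Let $X$ be the conformal vector of $F_+$ minus the Sugawara vector of these currents. Then $X$ is a Virasoro vector of central charge $c_X$ that commutes with the currents. Each $\psi_\al$ is a highest weight vector of weight $h$ for $X$, where
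$$(c_X,h)=(\tfrac12,\tfrac1{16})\ \text{ for }\Spin(7),\qquad (c_X,h)=(\tfrac7{10},\tfrac1{10})\ \text{ for }G_2 .$$
For $G_2$, the invariant three-form $\varphi$ can be scaled so that $\Phi=\frac16\varphi_{\al\bt\ga}\psi_\al\psi_\bt\psi_\ga$ and $X$ satisfy the Neveu--Schwarz relations. The element $\Phi$ also commutes with the currents, and $\Phi_{(n)}\psi_\al=0$ for $n\geq1$.

Put $\Sigma=\{X\}$ for $\Spin(7)$ and $\Sigma=\{X,\Phi\}$ for $G_2$. Since $F_+$ is unitary, the singular vectors at levels $2$ and $\frac32$ vanish in the modules generated by $\nu=\psi_\al$:
\begin{equation}\label{null}
\begin{aligned}
X_{(0)}X_{(0)}\nu&=\tfrac34X_{(-1)}\nu&&\text{for }\Spin(7),\\
X_{(0)}\Phi_{(0)}\nu&=\tfrac35\Phi_{(-1)}\nu&&\text{for }G_2 .
\end{aligned}
\end{equation}

\begin{lem}
The elements of $\Sigma$ are independent of the frame, and so define global sections of $V$.
\end{lem}

\begin{proof}
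A change of frame $g$ replaces $\psi_\al(z)$ by $g_{\al\bt}(z)\psi_\bt(z)$. On the subalgebra generated by $\A$ and $F_+$, the field $g(z)$ acts as the power series $\sum_k z^k\partial^kg/k!$, which is a point of the jet group of $K$. This group is connected, and its Lie algebra $\h[[z]]$ acts on $F_+$ through the modes $q(\xi)_{(k)}$ with $k\geq0$. These modes kill $\Sigma$.
\end{proof}

A {\em generalized connection} is an operation $\nabla_uv$ on $E$ that is $\A$-linear in $u$, satisfies $\nabla_u(fv)=f\nabla_uv+(\pi(u)f)v$, and preserves the pairing. Put $\omega_{ijk}=\langle\nabla_{e_i}e_j,e_k\rangle$. The {\em torsion} of $\nabla$ is the three-form
$$\Theta_{ijk}=\omega_{ijk}+\omega_{jki}+\omega_{kij}-t_{ijk}.$$
We call $\nabla$ {\em compatible} if
$$\omega_{iji}=d_j,\qquad \omega_{i\bt\bg}=0,\qquad (\omega_{i\bt\ga})_{\bt,\ga}\in\A\otimes\h\ \text{ for every }i.$$
This says that $\nabla$ induces the given divergence and preserves $E_\pm$ and the $K$-structure.

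The $K$-structure is {\em torsion-free} if there is a compatible connection with $\Theta=0$. For $G_2$ we allow, more generally, $\Theta=\tau\varphi$ with a constant $\tau\in\C$. For $\Spin(7)$ we put $\tau=0$ and omit all terms containing $\Phi$.

The basic example is the {\em flat model}. There $M$ is a point, $E=E_+$ has zero bracket, $V$ consists of free bosons and fermions, and $G=b_\al\psi_\al$. The Shatashvili--Vafa algebra of type $K$ is defined in \cite{shv} by the brackets that the elements
\begin{equation}\label{gens}
G_+,\qquad T_+,\qquad x,\qquad Sx\qquad(x\in\Sigma)
\end{equation}
have in the flat model, up to a change of normalization.

\begin{thm}\label{holonomy}
Suppose that there is a compatible connection with torsion $\tau\varphi$, where $\tau=0$ for $\Spin(7)$. Then the following hold.
\begin{enumerate}
\item $\GRic=0$, and $G_-$ commutes with all the elements (\ref{gens}).
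\item $c_+=12$ for $\Spin(7)$, and $c_+=\frac{21}2-\frac{49}5\tau^2$ for $G_2$.
\item The brackets of the elements (\ref{gens}) are normally ordered polynomials in these elements and their derivatives, given by formulas that depend only on $K$ and $\tau$. For $\tau=0$ they are the brackets of the Shatashvili--Vafa algebra.
\end{enumerate}
\end{thm}

\begin{proof}
Put $\Omega_i=\frac12\omega_{ijk}\psi_j\psi_k$ and $a_i=b_i-\Omega_i$. Since $\omega_{iji}=d_j$,
$$\Omega_{i(-1)}\psi_i=\psi_{i(-1)}\Omega_i+\partial(\Omega_{i(0)}\psi_i)=\tfrac12\omega_{ijk}\psi_i\psi_j\psi_k+\partial(d_j\psi_j).$$
Comparison with (\ref{Gloc}) gives $G=a_{i(-1)}\psi_i+\frac16\Theta_{ijk}\psi_i\psi_j\psi_k$. Each $a_i$ is fixed by $\sigma$, so
$$G_-=a_{\bb(-1)}\psi_\bb,\qquad G_+=\nu+\tau\Phi,\qquad\text{where }\ \nu=a_{\al(-1)}\psi_\al .$$
By compatibility, $a_i$ involves the fermions of $E_+$ only through the currents $q(\xi)$, $\xi\in\h$. Hence $a_i$ commutes with $\Sigma$, and so does $G_-$. Moreover $U\nu=a_{\al(-1)}U\psi_\al$ for every polynomial $U$ in the modes of $\Sigma$. Therefore $\nu$ is a highest weight vector of weight $h$ for $\Sigma$, and it satisfies (\ref{null}).

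For 1., note that $X_{(2)}G_+=0$. By (\ref{an1}) and skew symmetry, $G_{-(0)}G_+=-\partial r$. Since $X$ commutes with $G_-$, we get $X_{(2)}\partial r=0$. On the other hand, $X_{(2)}r=0$ and $X_{(1)}r=hr$, so $X_{(2)}\partial r=2hr$. As $h\neq0$, we conclude that $r=0$. Theorem \ref{equiv} now applies. In particular $Sx=G_{+(0)}x$ for $x\in\Sigma$, so $G_-$ commutes with all of (\ref{gens}).

The elements $T_-$, $T-T_F$ and $T_F-X$ all commute with $\Sigma$. Thus
\begin{equation}\label{TX}
\lb{T_+}{x}=\lb{X}{x}\qquad(x\in\Sigma).
\end{equation}

For 2., put $Y=X_{(1)}G_+=hG_++(\frac32-h)\tau\Phi$. By skew symmetry, $G_{+(1)}X=Y$ and $G_{+(2)}X=0$. By (\ref{TX}),
$$(G_{+(0)}X)_{(3)}G_+=-X_{(3)}G_{+(0)}G_+=-2X_{(3)}T_+=-c_X .$$
The operator $X_{(1)}$ kills the function $G_{+(2)}G_+$, so the commutator formula gives
$$G_{+(2)}Y=[G_{+(2)},X_{(1)}]G_+=-c_X+2Y_{(2)}G_+=-c_X+2G_{+(2)}Y .$$
Hence $G_{+(2)}Y=c_X$. We have $G_{+(2)}G_+=\frac23c_+$, and for $G_2$ we have $G_{+(2)}\Phi=\tau\Phi_{(2)}\Phi=\frac7{15}\tau$. Thus
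$$\tfrac23hc_++\tfrac7{15}(\tfrac32-h)\tau^2=c_X,$$
which gives the stated values.

For 3., call an element {\em universal} if it is a normally ordered polynomial in the elements (\ref{gens}) and their derivatives, given by a formula that depends only on $K$ and $\tau$. The derivation $S$ preserves universality, because $SG_+=2T_+$, $ST_+=\frac12\partial G_+$ and $S(Sx)=\partial x$.

The brackets among $G_+$ and $T_+$ are universal by Theorem \ref{equiv} and 2. So are the brackets within $\Sigma$, and the brackets $\lb{T_+}{x}$ by (\ref{TX}).

Let $x,x'\in\Sigma$. We have $Sx=\nu_{(0)}x+\tau\Phi_{(0)}x$, and skew symmetry gives
$$\nu_{(0)}\Phi=\Phi_{(0)}\nu,\qquad \nu_{(0)}X=-X_{(0)}\nu+h\,\partial\nu .$$
So $x_{(0)}\nu$ is universal, and hence so is $\lb{x}{G_+}$.

To see that $\lb{x}{Sx'}$ is universal, it suffices to treat $x_{(n)}x'_{(0)}\nu$ for $n\geq0$. For $n\geq1$, the commutation relations of $\Sigma$ and the highest weight property reduce this element to a fixed combination of $\nu$ and the $x''_{(0)}\nu$ with $x''\in\Sigma$. For $n=0$ and $\Spin(7)$, use (\ref{null}). For $n=0$ and $G_2$, the relation $\Phi_{(0)}^2=X_{(0)}$ and (\ref{null}) give
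\begin{gather*}
\Phi_{(0)}\Phi_{(0)}\nu=X_{(0)}\nu,\qquad \Phi_{(0)}X_{(0)}\nu=X_{(0)}\Phi_{(0)}\nu=\tfrac35\Phi_{(-1)}\nu,\\
X_{(0)}X_{(0)}\nu=\tfrac35\Phi_{(0)}\Phi_{(-1)}\nu=\tfrac35\big(2X_{(-1)}\nu-\Phi_{(-1)}\Phi_{(0)}\nu\big).
\end{gather*}
All of these are universal. The remaining brackets are obtained by applying $S$:
\begin{align*}
\lb{G_+}{Sx}&=2\lb{T_+}{x}-S\lb{G_+}{x},\\
\lb{T_+}{Sx}&=S\lb{T_+}{x}+\tfrac12\lambda\lb{G_+}{x},\\
\lb{Sx}{Sx'}&=S\lb{x}{Sx'}-(-1)^{|x|}\lb{x}{\partial x'} .
\end{align*}
Thus every bracket is universal. The flat model satisfies the hypothesis with $\omega=0$ and $\tau=0$, so the formulas for $\tau=0$ are those of the flat model.
\end{proof}

\begin{coro}
Let $(M,g)$ be a Riemannian manifold of dimension $8$ with holonomy contained in $\Spin(7)$. Then the global sections of its chiral de Rham complex contain two commuting sets of fields, each satisfying the relations of the $\Spin(7)$ Shatashvili--Vafa algebra with central charge $12$. The same holds in dimension $7$ for $G_2$, with central charge $\frac{21}2$.
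\end{coro}

\begin{proof}
Take $H=0$ and $\phi=0$ in Example \ref{sugra}. Both $E_+$ and $E_-$ are identified with $TM$, with pairings $\pm2g$, so both inherit a $K$-structure. Let $\nabla_u$ be the Levi-Civita derivative along $\pi(u)$. This generalized connection has zero torsion and is compatible with both structures. Apply Theorem \ref{holonomy} to $E_+$ and to $E_-$, and let $\Sigma_+$ and $\Sigma_-$ be the corresponding sets.

The two families of fields lie in the subalgebras generated by $\{G_+\}\cup\Sigma_+$ and by $\{G_-\}\cup\Sigma_-$. By the theorem, $G_\mp$ commutes with $G_\pm$ and with $\Sigma_\pm$. The sets $\Sigma_+$ and $\Sigma_-$ commute because they involve orthogonal fermions.
\end{proof}

The $G_2$ statement of this corollary is the theorem of Rodr\'iguez D\'iaz \cite{rd}.

\section{Appendix}

We write $\lb{a}{b}=\sum_{n\geq0}\lambda^n a_{(n)}b/n!$, and we say that $a$ and $b$ commute if this bracket vanishes. We use the following rules \cite{k}:
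\begin{gather*}
\lb{\partial a}{b}=-\lambda\lb{a}{b},\qquad \lb{a}{\partial b}=(\lambda+\partial)\lb{a}{b},\\
\lb{b}{a}=-(-1)^{|a||b|}[a\,{}_{-\lambda-\partial}\,b],\qquad
[a_{(m)},b_{(n)}]=\sum_{k\geq0}\binom mk(a_{(k)}b)_{(m+n-k)}.
\end{gather*}
If $a_{(n)}b=0$ for all $n\geq1$, then $a_{(-1)}b-(-1)^{|a||b|}b_{(-1)}a=\partial(a_{(0)}b)$.

\begin{lem}\label{wick}
Let $m_{ij}$, $m'_{ij}$, $P_{ijk}$ and $Q_{ijk}$ be antisymmetric arrays of functions. Put $\hat P=\frac16P_{ijk}\psi_i\psi_j\psi_k$, and define $\hat Q$ likewise. In $\B\otimes F$ we have
\begin{gather*}
(\tfrac12m_{ij}\psi_i\psi_j)_{(1)}(\tfrac12m'_{kl}\psi_k\psi_l)=-\tfrac12m_{ij}m'_{ij},\qquad \hat P_{(2)}\hat Q=-\tfrac16P_{ijk}Q_{ijk},\\
\hat P_{(1)}\hat Q=-\tfrac12P_{ikl}Q_{jkl}\psi_i\psi_j-\tfrac16(\partial P_{ijk})Q_{ijk}.
\end{gather*}
For a function $f$ and fixed indices $i,j$, which are not summed,
\begin{gather*}
(b_i\psi_i)_{(1)}\hat Q=-\hat Q_{(1)}(b_i\psi_i)=\tfrac12(\pi_iQ_{ikl})\psi_k\psi_l,\qquad (b_i\psi_i)_{(2)}\hat Q=0,\\
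(b_i\psi_i)_{(2)}(b_j\psi_j)=\delta_{ij}\,b_{i(1)}b_j,\qquad (b_i\psi_i)_{(1)}(f\psi_j)=\delta_{ij}\,\pi_if,\\
\lb{f\psi_j}{\hat Q}=\tfrac12fQ_{jkl}\psi_k\psi_l .
\end{gather*}
If moreover $i\neq j$, then
$$(b_i\psi_i)_{(1)}(b_j\psi_j)=(b_{i(1)}b_j)\psi_i\psi_j,\qquad \lb{f\psi_j}{b_i\psi_i}=(\pi_if)\psi_i\psi_j .$$
\end{lem}

\begin{proof}
Vertex operators on $\B\otimes F$ are tensor products, and $Y(b_i,z)f$ has singular part $(\pi_if)z^{-1}$. On $F$ we apply Wick's theorem with the propagator $\delta_{ij}/(z-w)$. The double contraction of $\psi_i\psi_j(z)$ with $\psi_k\psi_l(w)$ is
$$(\delta_{jk}\delta_{il}-\delta_{ik}\delta_{jl})(z-w)^{-2}.$$
The triple contraction of two cubic monomials is minus the determinant of the propagators. Expanding the coefficient functions at $w$ and collecting powers of $z-w$ gives the formulas.
\end{proof}

\begin{thebibliography}{EHKZ2}

\bibitem[ACS]{acs} T. Adamo, E. Casali and D. Skinner, A worldsheet theory for supergravity, {\em JHEP} 02 (2015), 116.

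\bibitem[AAG]{aag} L. \'Alvarez-C\'onsul, A. De Arriba de La Hera and M. Garcia-Fernandez, Chiral de Rham complex and the Hull--Strominger system, preprint (2023).

\bibitem[BHS]{bhs} D. Ben-Zvi, R. Heluani and M. Szczesny, Supersymmetry of the chiral de Rham complex, {\em Compos. Math.} 144 (2008), 503--521.

\bibitem[Br]{br} P. Bressler, The first Pontryagin class, {\em Compos. Math.} 143 (2007), 1127--1163.

\bibitem[CFMP]{cfmp} C. Callan, D. Friedan, E. Martinec and M. Perry, Strings in background fields, {\em Nuclear Phys. B} 262 (1985), 593--609.

\bibitem[CSW]{csw} A. Coimbra, C. Strickland-Constable and D. Waldram, Supergravity as generalised geometry I: type II theories, {\em JHEP} 11 (2011), 091.

\bibitem[DGG]{dgg} A. De Arriba de La Hera, M. Galdeano and M. Garcia-Fernandez, $G_2$-structures with torsion and the deformed Shatashvili--Vafa vertex algebra, preprint (2025).

\bibitem[EHKZ1]{ehkz1} J. Ekstrand, R. Heluani, J. K\"all\'en and M. Zabzine, Non-linear sigma models via the chiral de Rham complex, {\em Adv. Theor. Math. Phys.} 13 (2009), 1221--1254.

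\bibitem[EHKZ2]{ehkz2} J. Ekstrand, R. Heluani, J. K\"all\'en and M. Zabzine, Chiral de Rham complex on Riemannian manifolds and special holonomy, {\em Comm. Math. Phys.} 318 (2013), 575--613.

\bibitem[GF]{gf} M. Garcia-Fernandez, Torsion-free generalized connections and heterotic supergravity, {\em Comm. Math. Phys.} 332 (2014), 89--115.

\bibitem[GS]{gs} P. Goddard and A. Schwimmer, Factoring out free fermions and superconformal algebras, {\em Phys. Lett. B} 214 (1988), 209--214.

\bibitem[GMS]{gms} V. Gorbounov, F. Malikov and V. Schechtman, Gerbes of chiral differential operators II. Vertex algebroids, {\em Invent. Math.} 155 (2004), 605--680.

\bibitem[He1]{he1} R. Heluani, Supersymmetry of the chiral de Rham complex 2: commuting sectors, {\em Int. Math. Res. Not.} (2009), 953--987.

\bibitem[He2]{he2} R. Heluani, Recent advances and open questions on the susy structure of the chiral de Rham complex, {\em J. Phys. A} 50 (2017), 423002.

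\bibitem[HZ]{hz} R. Heluani and M. Zabzine, Superconformal structures on generalized Calabi--Yau metric manifolds, {\em Comm. Math. Phys.} 306 (2011), 333--364.

\bibitem[HSZ]{hsz} O. Hohm, W. Siegel and B. Zwiebach, Doubled $\alpha'$-geometry, {\em JHEP} 02 (2014), 065.

\bibitem[K]{k} V. Kac, {\em Vertex Algebras for Beginners}, second edition, Amer. Math. Soc., 1998.

\bibitem[KT]{kt} V. Kac and I. Todorov, Superconformal current algebras and their unitary representations, {\em Comm. Math. Phys.} 102 (1985), 337--347.

\bibitem[LL]{ll} B. Lian and A. Linshaw, Chiral equivariant cohomology I, {\em Adv. Math.} 209 (2007), 99--161.

\bibitem[MSV]{msv} F. Malikov, V. Schechtman and A. Vaintrob, Chiral de Rham complex, {\em Comm. Math. Phys.} 204 (1999), 439--473.

\bibitem[RD]{rd} L. Rodr\'iguez D\'iaz, $G_2$ holonomy manifolds are superconformal, preprint (2016).

\bibitem[\v SV]{sv} P. \v Severa and F. Valach, Courant algebroids, Poisson--Lie T-duality, and type II supergravities, {\em Comm. Math. Phys.} 375 (2020), 307--344.

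\bibitem[ShV]{shv} S. Shatashvili and C. Vafa, Superstrings and manifolds of exceptional holonomy, {\em Selecta Math.} 1 (1995), 347--381.

\bibitem[Y]{y} G. Yamskulna, Vertex Poisson algebras associated with Courant algebroids and their deformations; I, arXiv:math/0509122.

\end{thebibliography}

\end{document}
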